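\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\D{\partial}
\def\eps{\epsilon}
\def\LL{{\mathcal L}}
\def\WW{{\mathcal W}}
\def\DD{{\mathcal D}}
\def\JJ{{\mathcal J}}

\begin{document}

\title[The dispersion generalized Benjamin-Ono equation in $H^{-\alpha/2}$]{Global solutions of the dispersion generalized Benjamin-Ono equation down to $H^{-\alpha/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dispersion generalized Benjamin-Ono equation on the line, with dispersion of order $1+\alpha$ and $1<\alpha\le2$. Ai and Liu proved that it is locally well-posed in $H^s$ for $s>\frac34(1-\alpha)$. We show that their solutions are global, and that the sharp threshold for a priori bounds and for generic well-posedness is the lower exponent $s=-\alpha/2$. For $s\ge-\alpha/2$, every datum in $H^s$ has a global solution, and the equation is globally well-posed on a dense $G_\delta$ set of data. For $s<-\alpha/2$, norm inflation occurs at every datum. The proof combines interaction Morawetz estimates with a recursive removal of the interactions from high to low frequencies, and does not use integrability.
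\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns real valued solutions of the dispersion generalized Benjamin-Ono equation on the line,
\begin{equation}\label{BO}
(\D_t-|D|^\alpha\D_x)\phi=\tfrac12\D_x(\phi^2),\qquad \phi(0)=\phi_0 .
\end{equation}
The values $\alpha=1$ and $\alpha=2$ give the Benjamin-Ono and KdV equations. Both are completely integrable, while no such structure is known in between. We assume throughout that $1<\alpha\le2$. The flow conserves
\[
\int\phi^2\,dx,\qquad \int \big||D|^{\frac\alpha2}\phi\big|^2+\tfrac13\phi^3\,dx ,
\]
and commutes with the scaling $\phi\mapsto\lambda^\alpha\phi(\lambda^{1+\alpha}t,\lambda x)$, whose critical exponent is $\frac12-\alpha$.

The integrable cases are well understood. Killip-Visan \cite{KV} proved that KdV is globally well-posed in $H^{-1}$, after a priori bounds of B.~Liu \cite{Liu} and Buckmaster-Koch \cite{BK}. Below $H^{-1}$ it is ill-posed, by Molinet \cite{Mol}; see also Carles \cite{Carles}. Killip-Laurens-Visan \cite{KLV} proved that the Benjamin-Ono equation is globally well-posed in $H^s$ for $s>-\frac12$.

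For $1<\alpha<2$ the problem cannot be solved by iteration in any Sobolev space \cite{MST}. Herr \cite{Herr} obtained local well-posedness for $s>\frac34(1-\alpha)$ under an additional condition on the low frequencies. Herr-Ionescu-Kenig-Koch \cite{HIKK} proved global well-posedness in $L^2$, and Molinet-Zhu \cite{MZ} showed that it is unconditional when $\alpha>\frac{55}{38}$. The lowest regularity so far is due to Ai-Liu \cite{AL}, who proved local well-posedness in $H^s$ for $s>\frac34(1-\alpha)$ without Herr's condition. To our knowledge, for $1<\alpha<2$ there is no global result in $H^s$ with $s<0$, and no existence result in $H^s$ with $s<\frac34(1-\alpha)$.

Data in $H^\infty$ have unique global solutions in $C(\R;H^\infty)$; see \cite{HIKK} for $\alpha<2$. We call these solutions \emph{smooth}. We say that \eqref{BO} is \emph{globally well-posed at} $\phi_0\in H^s$ if, whenever smooth data converge to $\phi_0$ in $H^s$, the solutions converge in $C([-T,T];H^s)$ for every $T$. The limit is then independent of the sequence, and is a continuous function of $\phi_0$ on the set of such points. Global well-posedness in $H^s$ means that this set is all of $H^s$.

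Our main result is the following.

\begin{theorem}\label{t:main}
Let $1<\alpha\le2$ and $s<0$.
\begin{enumerate}[a)]
\item If $s>\frac34(1-\alpha)$, then \eqref{BO} is globally well-posed in $H^s$.
\item If $s\ge-\frac\alpha2$, then every $\phi_0\in H^s$ has a global distributional solution $\phi\in C(\R;H^s)\cap L^2_{loc}(\R^2)$ which is a limit of smooth solutions. Moreover, \eqref{BO} is globally well-posed at every point of a dense $G_\delta$ subset of $H^s$ containing $H^\infty$.
\item If $s<-\frac\alpha2$, then \eqref{BO} is well-posed at no point of $H^s$. For every $\phi_0\in H^s$ there are smooth solutions $\phi_n$ and times $t_n\to0$ such that $\phi_n(0)\to\phi_0$ in $H^s$ and $\|\phi_n(t_n)\|_{H^s}\to\infty$.
\end{enumerate}
\end{theorem}

Parts a) and b) rest on a substitute for a conservation law. By part c), its range is optimal.

\begin{theorem}\label{t:apriori}
Let $1<\alpha\le 2$, $-\frac\alpha2\le s<0$ and $\nu>0$. Smooth solutions with $\|\phi_0\|_{H^s}\le r_0$ satisfy
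\[
\|\phi(t)\|_{H^s}\le C(\alpha,s,\nu,r_0)\,\langle t\rangle^\nu\|\phi_0\|_{H^s},\qquad t\in\R .
\]
The same bound holds for the solutions in parts a) and b) of Theorem~\ref{t:main}.
\end{theorem}

Part a) makes the theorem of Ai-Liu global in its whole range, and is the only place where we use their result. The exponent $-\alpha/2$ interpolates between the sharp thresholds of the two integrable equations. The natural conjecture is that \eqref{BO} is well-posed at \emph{every} point of $H^s$ for $s\ge-\alpha/2$. We do not prove this. For $1<\alpha<2$ and $-\frac\alpha2\le s\le\frac34(1-\alpha)$, it remains open whether the exceptional meagre set in part b) is empty.

Near the exponent $\frac34(1-\alpha)$, the cubic self-interaction of a wave packet ceases to be perturbative. We go further by using its sign, which is defocusing when $\alpha>1$. This is the sign behind the modulational stability of small periodic waves \cite{Johnson}. To exploit it we follow the method of Ifrim-Tataru \cite{IT1,IT4} for cubic defocusing flows, which Ifrim-Martinez-Tataru \cite{IMT} have extended to Schr\"odinger models at negative regularity. From \cite{IT1,IT4} we take the density-flux identities with quartic corrections, and the derivation of $L^6$ and bilinear $L^2$ bounds from interaction Morawetz identities. These ideas go back to the modified energies of \cite{CKSTT} and the bilinear virial identities of \cite{PV}. The passage from weak-strong uniqueness to generic well-posedness is a known principle; see \cite{DS,Galeati}.

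The additional difficulty here is the quadratic nonlinearity. A wave of frequency $L$ and $L^2$ norm $M_L$ carries a low frequency mean flow of $L^1$ norm $L^{-\alpha}M_L^2$, which explains the threshold. Near the threshold, the errors left by a quadratic normal form for this interaction are too large. We instead subtract the full corrected density of the wave, whose error is integrable in space and time. This is done recursively, from high frequencies down, and produces one renormalized unknown for each dyadic scale.

Section~\ref{s:nf} constructs the densities and fluxes. Section~\ref{s:full} states the main estimate, defines the renormalization and bounds the source terms. Section~\ref{s:morawetz} proves the Strichartz and bilinear estimates and closes the bootstrap. The last two sections deduce the theorems above.

\section{Normal form analysis}\label{s:nf}

In this section we construct approximate conservation laws for a model equation at unit frequency. From now on we work with $u=\phi/2$, which solves
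\begin{equation}\label{eq}
\LL u=\D_x(u^2),\qquad \LL=\D_t-i\omega(D),\qquad\omega(\xi)=\xi|\xi|^\alpha .
\end{equation}

\subsection{Multi-linear notation}

The letters $K,L,N$ denote dyadic numbers $\ge1$. Fix an even function $\psi\in C_c^\infty([-2,2])$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Set $P_{\le N}=\psi(D/N)$, $P_{>N}=1-P_{\le N}$, $P_1=P_{\le 1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We write $T_yf=f(\cdot+y)$, and $f^+$ for the positive frequency part of $f$.

For a symbol $k$ on $\R^n$, let $k[f_1,\dots,f_n]$ be the associated translation invariant operator, normalized so that $k=1$ gives the product. We put $k[f]=k[f,\dots,f]$ and
\[
\xi_{ij}=\xi_i+\xi_j,\qquad\zeta=\sum\xi_j,\qquad\Omega=\sum\omega(\xi_j),\qquad|\xi|=\max|\xi_j| .
\]

Let $\WW$ be the algebra of Fourier transforms of finite measures. It contains $C_c^\infty$ and is stable under linear substitutions. For $\beta>0$, the functions $|\xi|^\beta$ and $\operatorname{sgn}(\xi)|\xi|^\beta$ on $\R$ belong to $\WW$ locally. By Wiener's lemma, so does the reciprocal of a nonvanishing function which is locally in $\WW$. If $k\in\WW$, then $k[f_1,\dots,f_n]$ is a superposition of products of translates of the $f_j$, with total weight $\|k\|_\WW$. The symbol
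\[
\gamma(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}=\int_0^1\omega'(h\xi_1-(1-h)\xi_2)\,dh
\]
is locally in $\WW$, and is smooth and positive for $\xi_1\xi_2<0$.

We write $f\prec g$ if $|f(t,x)|\le\int g(t,x-y)\,d\nu(y)$ for a positive measure $\nu$ of mass $O(1)$, independent of $t$. If $f_1\prec g$ and $f_2\prec g$, then $f_1f_2\prec g^2$.

Let $k\in\WW$ have compact support. A frequency $\xi_i$ is \emph{high} if $|\xi_i|\gtrsim1$ on the support of $k$. A pair $(\xi_i,\xi_j)$ is \emph{separated} if $|\xi_i|-|\xi_j|$ has a fixed sign and size $\gtrsim1$ there. A pair is \emph{good} if it is separated, or if $k=\xi_{ij}k'$ with $k'\in\WW$, where $\xi_i,\xi_j$ are high and of fixed opposite signs for $k'$. For two disjoint good pairs, both factors are to be extracted at once.

We put $c_0=2^{-10}$, and fix dyadic constants $\delta\ll c_0$, $C_0\gg\delta^{-1}$ and $\Lambda\gg C_0$, in this order and depending only on $\alpha$.

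\subsection{The model equation}

Define
\[
q_0=\psi(\xi_1)\psi(\xi_2)-\psi(2\xi_1)\psi(2\xi_2),\qquad q=\psi(2\zeta/\delta)q_0,\qquad q_L=q(\cdot/L).
\]
Thus $q_L$ selects inputs of frequency about $L$ whose output has frequency at most $\delta L$. We remove these interactions above the scale $\Lambda$ by setting
\[
m=1-\sum_{L\ge\Lambda}q_L,\qquad m_N=m(\cdot/N)=1-\sum_{L\ge\Lambda N}q_L .
\]
The symbol $m$ is real, smooth, even and symmetric. It equals $1$ for $|\xi|\le\Lambda/2$ and on the coordinate axes. Since the sum telescopes, $m$ has compact support in each strip $|\zeta|\le C$.

Suppose that $v$ is real and
\begin{equation}\label{model}
\LL v=\D_x m[v]+F .
\end{equation}
For a symmetric symbol $\sigma$ on $\R^n$ we then have
\begin{equation}\label{dt}
\D_t\sigma[v]=i(\Omega\sigma)[v]+i(\DD\sigma)[v]+n\,\sigma[v,\dots,v,F],
\end{equation}
where $\DD\sigma$ is the symmetrization of
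\[
n(\xi_n+\xi_{n+1})\,m(\xi_n,\xi_{n+1})\,\sigma(\xi_1,\dots,\xi_{n-1},\xi_n+\xi_{n+1}).
\]

\subsection{Division of symbols}

We call $a(\xi_1,\xi_2)$ \emph{admissible} if it is real, smooth, even and symmetric, is supported in $|\xi|\le4$, and is constant for $|\xi|\le\frac14$.

\begin{lemma}\label{l:div}
Let $a$ be admissible. There are real symmetric symbols $\sigma_3,j_3,\sigma_4,j_4,g_4\in\WW$, the first four of them even, such that
\begin{equation}\label{div}
\DD a+\Omega\sigma_3=\zeta j_3,\qquad \DD\sigma_3+\Omega\sigma_4=\zeta j_4+g_4\qquad\text{for }|\zeta|\le\delta .
\end{equation}
They depend linearly on $a$, are supported in a fixed ball, and have norms bounded by a fixed $C^k$ norm of $a$. Further:
\begin{enumerate}[a)]
\item On the support of $\sigma_3$, and of $j_3$ if $a(0)=0$, two frequencies exceed $c_0$ in size. On the supports of $\sigma_4$ and $j_4$, all four do.
\item The symbol $g_4$ is a finite sum of symbols with two disjoint good pairs.
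\end{enumerate}
\end{lemma}

\begin{proof}
We solve each equation on the pieces of a smooth, even partition of unity of the slab $|\zeta|\le2\delta$. We then multiply by $\psi(\zeta/\delta)$ and symmetrize. Note that $\DD$ does not change $\zeta$.

\emph{The cubic equation.} The symbol
\[
\DD a=\frac23\sum_{cyclic}\xi_{23}\,m(\xi_2,\xi_3)\,a(\xi_1,\xi_{23})
\]
is smooth, odd and compactly supported. Up to relabeling, three regions cover the slab.

(I) $|\xi|\le\frac18$. Here $\DD a=\frac43a(0)\zeta$, and we take $\sigma_3=0$, $j_3=\frac43a(0)$.

(II) $|\xi|\ge\frac1{16}$, $\min|\xi_j|\ge|\xi|/100$ and $|\xi_2|-|\xi_3|\ge|\xi|/4$. On $\zeta=0$ we have $|\Omega|\approx|\xi|^{1+\alpha}$, by the strict convexity of $\omega$ on $(0,\infty)$. As $\delta$ is small, we may take
\begin{equation}\label{II}
\sigma_3=\frac{\DD a}{\omega'(\xi_1)\zeta-\Omega},\qquad j_3=\omega'(\xi_1)\sigma_3 .
\end{equation}

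(III) $|\xi|\ge\frac1{16}$ and $|\xi_3|\le|\xi|/50$. At $\xi_3=0$ we have $\DD a=\xi_{12}d$, where
\[
d(\xi_1,\xi_2)=\tfrac23\big(a(\xi_1,\xi_2)+m(\xi_1,\xi_2)a(0,\xi_{12})\big).
\]
Hence $\DD a=\zeta d+\xi_3e$ with $e$ smooth. With $\gamma=\gamma(\xi_1,\xi_2)$ we also have $\Omega=\zeta\gamma-\xi_3(\gamma-|\xi_3|^\alpha)$, and $\gamma-|\xi_3|^\alpha\approx|\xi|^\alpha$. We take
\begin{equation}\label{III}
\sigma_3=\frac{e}{\gamma-|\xi_3|^\alpha},\qquad j_3=d+\gamma\sigma_3 .
\end{equation}

Let $\sigma_3^{sm}$ be the smooth, even, symmetric symbol obtained by deleting $|\xi_3|^\alpha$ in \eqref{III}.

\emph{The quartic equation.} The symbol $\DD\sigma_3$ lies in $\WW$, has compact support, and vanishes for $|\xi|\le\frac1{32}$. Consider a nonzero point with $\zeta=0$, ordered so that $|\xi_1|\ge\dots\ge|\xi_4|$. Then $|\xi_1|>|\xi_3|$ and $|\xi_2|>|\xi_4|$, unless three of the $|\xi_j|$ coincide. In that case the point is, up to permutation, a multiple of $(1,1,1,-3)$ or of $(1,-1,1,-1)$. Outside narrow conic neighborhoods of these rays we therefore have two disjoint separated pairs, and we put $\DD\sigma_3$ into $g_4$. Near the multiples of $(1,1,1,-3)$ we have $\Omega\ne0$, and we take $\sigma_4=-\DD\sigma_3/\Omega$ and $j_4=g_4=0$.

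It remains to work near the diagonal $\{(r,-r,r,-r):r>0\}$. There $\DD(\sigma_3-\sigma_3^{sm})$ is a sum of terms $\xi_{ij}|\xi_{ij}|^\alpha k$, where $k\in\WW$ and $\xi_i\xi_j<0$. Since $\alpha>1$, such a term equals $\xi_{ij}^2k'$ with $k'\in\WW$. We write, for instance,
\[
\xi_{34}^2k'=\zeta\,\xi_{34}k'-\xi_{12}\xi_{34}k',
\]
and assign $\xi_{34}k'$ to $j_4$ and the last term to $g_4$.

The smooth symbol $\DD\sigma_3^{sm}$ is odd and symmetric, so it vanishes at all points $(\xi,-\xi,\eta,-\eta)$ and their permutations. In the coordinates $(\xi_1,\xi_{12},\xi_{14},\zeta)$, Taylor's formula at fixed $\xi_1$ gives
\begin{equation}\label{had}
\DD\sigma_3^{sm}=\xi_{12}\xi_{14}Q_1+\zeta Q_2,\qquad \Omega=\xi_{12}\xi_{14}\Omega_1+\zeta\Omega_2,
\end{equation}
with smooth coefficients. Here $\Omega_1$ is an average of $\omega''$ over positive frequencies, so $\Omega_1>0$. We take $\sigma_4=-Q_1/\Omega_1$ and add $Q_2+\Omega_2\sigma_4$ to $j_4$. The support properties follow from the construction.
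\end{proof}

Near the diagonal, $\sigma_4$ is smooth, and $j_4$ is smooth up to terms with a good pair which vanish on the diagonal. We need the diagonal values for one class of symbols. A \emph{band} is an interval $I\subset(\frac14,4)$ of length at most $\delta/2$. A \emph{band symbol} has the form
\[
a(\xi_1,\xi_2)=B(\xi_1,-\xi_2)+B(-\xi_1,\xi_2),
\]
where $B$ is real, smooth, symmetric and supported in $I\times I$. We write $B_0(r)=B(r,r)$.

\begin{lemma}\label{l:diag}
For a band symbol and $r\in I$,
\[
(j_4-\omega'(r)\sigma_4)(r,-r,r,-r)=\beta_0(r)B_0(r)+\beta_1(r)B_0'(r),
\]
where $\beta_0$ does not depend on $B$, and
\[
\beta_1(r)=\frac23\,r^{1-\alpha}\Big(\frac1{1+\alpha}-\frac1{2^{1+\alpha}-2}\Big)>0 .
\]
\end{lemma}

\begin{proof}
On the diagonal $\Omega_2=\omega'(r)$, so the left side equals $Q_2$. By \eqref{had}, this is $\frac14\frac{d}{dh}\DD\sigma_3^{sm}(r+h,-r+h,r+h,-r+h)$ at $h=0$. At these points $m=1$, and $\DD\sigma_3^{sm}$ is one half of a sum over six pairs. Four pairs have sum $2h$, and two have sums $\pm2r+2h$. Using evenness we obtain
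\[
Q_2=\sigma_3(r,-r,0)+\tfrac14g'(0),\qquad g(h)=(2r+2h)\,\sigma_3(r-h,r-h,-2r-2h).
\]

For small $\eta$,
\[
\DD a(r,-r-\eta,\eta)=\tfrac23\big((r+\eta)B_0(r+\eta)-rB_0(r)\big).
\]
Hence \eqref{III} gives $\sigma_3(r,-r,0)=\frac23(rB_0)'/\omega'(r)$.

Since $2r$ is away from $I$,
\[
\DD a(r-h,r-h,-2r-2h)=-\tfrac43(r+3h)B(r-h,r+3h),
\]
and $B(r-h,r+3h)=B_0(r)+hB_0'(r)+O(h^2)$. By \eqref{II}, near this point $\sigma_3$ is $\DD a$ times a smooth function independent of $a$. At $h=0$ that function equals $1/(\omega(2r)-2\omega(r))$. The coefficient of $B_0'$ in $Q_2$ is therefore
\[
\frac23\Big(\frac r{\omega'(r)}-\frac{r^2}{\omega(2r)-2\omega(r)}\Big)=\beta_1(r).
\]
It is positive because $2^{1+\alpha}>3+\alpha$ for $\alpha>1$.
\end{proof}

\subsection{Densities and fluxes}

Let $a$ be admissible, and let $\kappa\in\WW(\R)$ be real, even and supported in $[-\delta,\delta]$. Put $\sigma_2=a$ and $j_2=\gamma a$. The associated \emph{density} and \emph{flux at scale $N$} are
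\[
\rho=\kappa(D/N)\sum_{n=2}^4N^{-(n-2)\alpha}\sigma_n(\cdot/N)[v],\qquad
j=N^\alpha\kappa(D/N)\sum_{n=2}^4N^{-(n-2)\alpha}j_n(\cdot/N)[v].
\]
We define $R$ by
\begin{equation}\label{df}
\D_t\rho=\D_xj+R .
\end{equation}
If $N=1$ and $v$ solves \eqref{model}, then \eqref{dt} and \eqref{div} give
\begin{equation}\label{R}
R=\kappa(D)\Big(ig_4[v]+i\DD\sigma_4[v]+2a[v,F]+3\sigma_3[v,v,F]+4\sigma_4[v,v,v,F]\Big).
\end{equation}
The formula at scale $N$, with $m_N$ in place of $m$, follows by scaling.

One density plays a special role. For $n\ge0$ let
\[
a_n=\psi(16\zeta)\,q_0\,\gamma^{-n-1},\qquad\kappa_n=\psi(2\zeta/\delta)|\zeta|^{n\alpha}.
\]
The $a_n$ are admissible and vanish near the origin. We have $\|a_n\|_{C^k}\le C^{n+1}$ and $\|\kappa_n\|_\WW\lesssim(C\delta^\alpha)^n$, with $C$ independent of $\delta$. So for small $\delta$ we may sum the densities and fluxes of the pairs $(a_n,\kappa_n)$. Call the sums $\rho^*$ and $j^*$. Since $\sum\kappa_na_n(\gamma-|\zeta|^\alpha)=q$, at scale $L$ we have
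\begin{equation}\label{star}
L^{-\alpha}(j^*-|D|^\alpha\rho^*)=q_L[v]+J,
\end{equation}
where $J$ consists of cubic and quartic terms. Every term of $\rho^*$ and $J$ has two inputs of frequency at least $c_0L$, and has output frequency at most $\delta L$.

\section{Estimates for the full equation}\label{s:full}

Here we state our main estimate and reduce it to space-time bounds. It is phrased in terms of a frequency envelope $(M_K)$, in the spirit of Tao \cite{Tao}. We set
\[
\mu_K=\sum_{L\ge K}L^{-\alpha}M_L^2 ,
\]
and assume, for a dyadic number $K_0$ and all $K$, that
\begin{gather}
0<M_K\le M_{2K}\le4M_K,\qquad M_K=M_{K_0}\ \text{ if }K\le K_0,\label{E1}\\
K^{\frac12}\mu_K\le\eps M_K .\label{E2}
\end{gather}
Condition \eqref{E2} implies
\begin{equation}\label{small}
K^{\frac12-\alpha}M_K\le\eps,\qquad\mu_K\le\mu_1\le\eps^2 .
\end{equation}

\begin{theorem}\label{t:env}
For each $A\ge1$ there are $\eps_0,C>0$, depending only on $\alpha$ and $A$, with the following property. Assume \eqref{E1} and \eqref{E2} with $\eps\le\eps_0$, and let $T\le K_0^A$. Let $u$ be a smooth solution of \eqref{eq} with $\|P_{\le K}u(0)\|_{L^2}\le\frac12M_K$ for all $K$. Then $\|P_{\le K}u(t)\|_{L^2}\le M_K$ for all $K$ and $t\in[0,T]$. Moreover, for $N\ge K\ge K_0$ and $t,t'\in[0,T]$ we have
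\begin{enumerate}[a)]
\item the almost conservation law
\[
\big|\|P_{\le K}u(t)\|_{L^2}^2-\|P_{\le K}u(0)\|_{L^2}^2\big|\le C\eps M_K^2,
\]
\item the local smoothing bound
\[
\sup_y\int_0^T\int_y^{y+1}|P_{>K}u|^2\,dx\,dt\le C\mu_K,
\]
\item the equicontinuity bound
\[
\|P_{\le K}(u(t)-u(t'))\|_{L^2}\le C_{K,T}\,\mu_N+C_N|t-t'| .
\]
\end{enumerate}
\end{theorem}

\subsection{The bootstrap argument}

The function $t\mapsto\sup_K\|P_{\le K}u(t)\|_{L^2}/M_K$ is continuous. We may therefore assume that
\begin{equation}\label{boot}
\|P_{\le K}u\|_{L^\infty L^2}\le M_K\qquad\text{for all }K,
\end{equation}
provided that we improve this bound. Space-time norms are taken on $[0,T]\times\R$, and $L^p$ stands for $L^p_{t,x}$. Implicit constants may depend on $\alpha$ and $A$, but not on $u$, $T$, $K_0$ or $\eps$.

\subsection{The renormalization}

Since $u$ is smooth, there is $L_*$ such that
\begin{equation}\label{Lstar}
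\|\D_xq_L[u]\|_{L^1}\le L^{-\alpha}M_1^2\qquad\text{for }L>L_* .
\end{equation}
No constant will depend on $L_*$. We define functions $v^N$ for $N\ge1$, and $\varrho_L,J_L$ for $L\ge\Lambda$, by descending induction. For $L>L_*$ we put $\varrho_L=J_L=0$. In general we put
\[
v^N=u-\sum_{L\ge\Lambda N}\varrho_L .
\]
For $L\le L_*$ we let $\varrho_L=L^{-\alpha}\rho^*$ and $J_L=J$, both built from $v^L$ at scale $L$ as in \eqref{star}. From now on, every density at scale $N$ is built from $v^N$.

Define $R_L$ and $F^N$ by
\[
\LL\varrho_L=\D_x(q_L[v^L]+J_L)+R_L,\qquad\LL v^N=\D_xm_N[v^N]+F^N .
\]
For $L\le L_*$, the function $L^\alpha R_L$ is the remainder in \eqref{df} for $\rho^*$. For $L>L_*$ we have $R_L=-\D_xq_L[u]$.

If $L=\Lambda N$, then $v^N=v^{2N}-\varrho_L$ and $m_N=m_{2N}-q_L$. Hence $F^N-F^{2N}=\D_xE_L-R_L$, where
\begin{equation}\label{EL}
E_L=m_N[v^{2N}+v^N,\varrho_L]-\sum_{2L\le L'<\Lambda L}q_L[v^{2N}+v^L,\varrho_{L'}]-J_L .
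\end{equation}
For $L>L_*$ we have $E_L=0$, and for $\Lambda N>L_*$ we have $F^N=-\sum_{L\ge\Lambda N}R_L$. It follows that for every $N$,
\begin{equation}\label{F}
F^N=\sum_{L\ge\Lambda N}(\D_xE_L-R_L).
\end{equation}

A \emph{factor at scale $N$} is a function $p(D/N)v^L$, where $L\approx N$ and $p\in\WW$ has compact support. It is \emph{high} if $p$ vanishes near zero. A \emph{form of degree $n$ at scale $N$} is a function
\[
N^{-(n-2)\alpha}k(\cdot/N)[v^{L_1},\dots,v^{L_n}],\qquad L_j\approx N,
\]
where $k\in\WW$ has compact support. Constants may depend on the ratios $L/N$ and on the norms and supports of the symbols. In particular they are uniform under translation of each factor. A form is a superposition of products of factors. After a finite partition of unity, we may assume that each of them has a prescribed small frequency support.

By \eqref{EL}, for fixed $C$ the function $P_{\le CL}E_L$ is a sum of forms of degree at least three at scale $L$. Each of them has two inputs of frequency at least $c_0L$.

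\subsection{Bounds on the renormalized variables}

Put
\[
z_N=P_Nv^N,\qquad b_N=P_{\le2N}v^N,\qquad H_N=\sum_{L\ge c_0N/8}(N/L)^{10}|z_L| .
\]
Note that $z_N=P_Nb_N$. By \eqref{E1}, the weight in $H_N$ dominates the growth in $L$ of all bounds on $z_L$ below.

\begin{lemma}\label{l:point}
a) We have
\[
\|\varrho_L\|_{L^\infty L^1}\lesssim L^{-\alpha}M_L^2,\qquad\|P_{\le K}(v^N-u)\|_{L^\infty L^2}\lesssim K^{\frac12}\mu_N .
\]
Every factor $f$ at scale $N$ satisfies $\|f\|_{L^\infty L^2}\lesssim M_N$ and $\|f\|_{L^\infty}\lesssim N^{\frac12}M_N\le\eps N^\alpha$.

b) Every factor $f$ at scale $N$ with frequencies at least $c_0N/2$ satisfies $f\prec H_N$. Further, $\varrho_L\prec L^{-\alpha}H_L^2$.
\end{lemma}

\begin{proof}
a) Suppose that the first bound holds with constant $B$ at all scales above $N$. Bernstein's inequality gives the second bound with constant $O(B)$. By \eqref{boot} and \eqref{E2}, the factors in $\varrho_N$ then have $L^2_x$ norm $O((1+B\eps)M_N)$. Using \eqref{small} for the cubic and quartic terms, we obtain the first bound at scale $N$ with constant $O((1+B\eps)^4)$. The induction closes for small $\eps$, and the remaining claims follow.

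b) Let $Z_L=p_0(D/L)v^L$. Here $p_0\in C_c^\infty$ is fixed, vanishes for $|\xi|\le c_0/2$, and equals $1$ on all frequencies of size at least $2c_0/3$ which occur in $\rho^*$. By Lemma~\ref{l:div} and part a),
\[
\varrho_L\prec L^{-\alpha}|Z_L|^2\prec\eps|Z_L| .
\]
Write $f=\sum_{N'}p(D/N)P_{N'}v^L$, and replace $v^L$ by $v^{N'}$ in each term. The error is a bounded sum of terms $\pm p(D/N)P_{N'}\varrho_{L'}$ with $L'\approx N$. As $\varrho_{L'}$ has frequencies at most $\delta L'$, only $L'\ge2N$ contribute. Thus
\[
f\prec H_N+\eps\sum_{2N\le L'\lesssim N}|Z_{L'}|,
\]
where the sum is absent for large $N$. We apply this with $f=Z_N$ and use $H_{L'}\lesssim H_N$. Descending induction gives $Z_N\prec H_N$, and both claims follow.
\end{proof}

\subsection{Multi-linear estimates}

Solitons rule out space-time bounds which are uniform in $T$. We allow for this by a loss at low frequency, setting
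\[
\Gamma_N=1+(K_0/N)^A,\qquad Y_N=\Gamma_NN^{-\alpha}M_N^4 .
\]
Let $1\le X_6\le X$ be the smallest constants such that, for all $y$,
\begin{align}
N^{-2\alpha}\|z_N\|_{L^6}^6&\le X_6Y_N, &&N\ge1,\label{S}\\
\|z_NT_yb_K\|_{L^2}^2&\le X\Gamma_KN^{-\alpha}M_N^2M_K^2, &&K\le N/C_0,\label{T}\\
\|\D_x(z_N^+T_y\overline{z_K^+})\|_{L^2}^2&\le XN^2Y_N, &&2\le K\le N<C_0K,\label{D}\\
\|R_L\|_{L^1}&\le X\Gamma_LL^{-\alpha}M_L^2, &&L\ge\Lambda.\label{RL}
\end{align}
They are finite because $u$ is smooth and $v^N=u$ for large $N$. We will show that $X\lesssim1$. When $N\lesssim1$ we have $\Gamma_N\gtrsim T$. In that case \eqref{S}, and parts a)--c) of the next lemma, follow from Lemma~\ref{l:point} with constants $O(1)$.

\begin{lemma}\label{l:prod}
Let $f,g,h$ be factors at scale $N$.
\begin{enumerate}[a)]
\item If $f$ is high, then $N^{-2\alpha}\|f\|_{L^6}^6\lesssim X_6Y_N$. The same holds for $H_N$.
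\item If the frequencies of $f$ and $g$ are separated, then $\|fg\|_{L^2}^2\lesssim XY_N$. If $f$ and $g$ are high, with frequencies of opposite signs, then $\|\D_x(fg)\|_{L^2}^2\lesssim N^2XY_N$.
\item If $f$ is high, then $N^{-2\alpha}\|fgh\|_{L^2}^2\lesssim(X_6+\eps^2X)Y_N$.
\item If $L/N$ is large enough in terms of the parameters of $g$, then
\[
\|H_Lg\|_{L^2}^2\lesssim X\Gamma_NL^{-\alpha}M_L^2M_N^2 .
\]
For translates of $P_{\le4N}v^N$, it suffices that $L\ge\Lambda N$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The bound for $H_N$ follows from \eqref{S}. Unless $N\lesssim1$, Lemma~\ref{l:point} shows that a high factor satisfies $f\prec H_{N'}$ for some $N'\approx N$.

b) If $f$ is high and $L\approx N$, then $\|fT_y\varrho_L\|_{L^2}^2\lesssim X_6Y_N$, by a) and Lemma~\ref{l:point}. So in a factor which multiplies a high factor, we may change the superscript of $v$ to any comparable one.

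Suppose first that $f$ and $g$ are both high, with frequencies of opposite signs. After a dyadic decomposition and a change of superscripts, $fg$ is a superposition of translates of products $z_{N'}^+T_y\overline{z_{K'}^+}$ with $N',K'\approx N$. We apply \eqref{D} if the ratio of $N'$ and $K'$ is less than $C_0$, and \eqref{T} otherwise. This proves the second claim. If the frequencies are also separated, then $fg$ has frequencies $\approx N$ and we may remove $\D_x$. Since $|fg|=|f\bar g|$, this covers all separated pairs of high factors.

In a general separated pair, one factor, say $f$, is high. It remains to treat the part of $g$ with frequencies at most $K=cN$, for a small $c$. Changing the superscript turns this part into a multiplier applied to $b_K$. Then we use $f\prec H_{N'}$ and \eqref{T}.

c) Split $g$ and $h$ into high parts and parts separated from $f$. For three high factors use a). Otherwise use b), with the third factor in $L^\infty$.

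d) For some $K\approx N$, the factor $g$ is a multiplier applied to $b_K$, plus multipliers applied to boundedly many $\varrho_{N'}$ with $N'\approx N$. For $P_{\le4N}v^N$ we may take $K=4N$. If $c_0L/8\ge C_0K$, then \eqref{T} bounds the contribution of $b_K$. Next,
\[
\varrho_{N'}\prec N^{-\alpha}\sum_{K'\gtrsim N}(N/K')^{10}|z_{K'}|^2 .
\]
If $C_0K'\le c_0L/8$, we use $z_{K'}^2\prec K'^\alpha|b_{K'}|$ and \eqref{T}. Otherwise $K'\gtrsim L$, and we use H\"older's inequality with a). In both cases, by \eqref{E1},
\[
N^{-\alpha}\|H_LT_yz_{K'}^2\|_{L^2}\lesssim(K'/N)^5(X\Gamma_N)^{\frac12}L^{-\frac\alpha2}M_LM_N .
\]
Summing in $K'$ completes the proof.
\end{proof}

\begin{lemma}\label{l:forms}
Let $\Phi$ be a form of degree $n$ at scale $N$, with symbol supported where $|\xi|\gtrsim1$ and $|\zeta|\le|\xi|/4$.
\begin{enumerate}[a)]
\item If $n\ge5$, then $\|\Phi\|_{L^1}\lesssim N^{-2\alpha}\big((XX_6)^{\frac12}+\eps X\big)Y_N$.
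\item If $n\ge3$ and two frequencies exceed $c_0$ in size on the support, then $\Phi$ is a superposition of products $fG$ with $f\prec H_N$ and $\|G\|_{L^2}^2\lesssim N^{-2\alpha}XY_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose the symbol into small boxes. The two largest frequencies are high. If $n=3$ or $n=5$, the largest and the smallest frequency are separated, since $\min|\xi_j|\ge\frac9{10}|\xi|$ would force $|\zeta|\ge\frac7{10}|\xi|$.

For $n=5$ we apply Lemma~\ref{l:prod} b) to this pair, and Lemma~\ref{l:prod} c) to the other three factors. For $n\ge6$ we apply c) to two triples, each containing a high factor, and put the other factors in $L^\infty$. This proves a).

In b), for $n=3$ we take for $f$ the factor of middle frequency. For $n\ge4$ we take one of the two factors of frequency at least $c_0N/2$, and apply c) to a triple containing the other.
\end{proof}

\subsection{Bounds on the source terms}

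\begin{lemma}\label{l:source}
Let $g$ be a factor at scale $N$, and fix $C\ge1$. If $C'\ge\Lambda$ is large enough, then
\[
\sum_{L\ge\Lambda N}\|g\,P_{\le CN}R_L\|_{L^1}+\sum_{L\ge C'N}\|g\,P_{\le CN}\D_xE_L\|_{L^1}\lesssim\eps X\Gamma_NM_N^2 .
\]
For translates of $P_{\le4N}v^N$ and $C=4$ we may take $C'=\Lambda$, so that
\begin{equation}\label{vF}
\|T_yP_{\le4N}v^N\cdot P_{\le4N}F^N\|_{L^1}\lesssim\eps X\Gamma_NM_N^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{RL}, the first sum is $O(N^{\frac12}M_N\cdot X\Gamma_N\mu_N)$, and we use \eqref{E2}.

In the second sum we may replace $E_L$ by $P_{\le c_0L/8}E_L$, to which Lemma~\ref{l:forms} b) applies at scale $L$. Together with Lemma~\ref{l:prod} d), this gives
\[
\|g\,P_{\le CN}\D_xE_L\|_{L^1}\lesssim N\cdot(X\Gamma_N)^{\frac12}L^{-\frac\alpha2}M_LM_N\cdot(X\Gamma_L)^{\frac12}L^{-\frac{3\alpha}2}M_L^2 .
\]
The sum over $L$ is bounded by a constant times
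\[
X\Gamma_NM_NN^{1-\frac\alpha2}\mu_N^{\frac32}=X\Gamma_NM_N\,(N^{\frac12}\mu_N)\,(N^{1-\alpha}\mu_N)^{\frac12}\le\eps^2X\Gamma_NM_N^2 .
\qedhere
\]
\end{proof}

\begin{proposition}\label{p:R}
Every density at scale $N$ satisfies
\[
\|\rho\|_{L^\infty L^1}\lesssim M_N^2,\qquad\|R\|_{L^1}\lesssim\eps X\Gamma_NM_N^2,
\]
with constants proportional to $\|a\|_{C^k}\|\kappa\|_\WW$.
\end{proposition}

\begin{proof}
The first bound follows from Lemma~\ref{l:point}. For the second we use \eqref{R}.

The terms with $g_4$ and $\DD\sigma_4$ are $N^{1+\alpha}$ times forms of degrees four and five. We estimate the former by Lemma~\ref{l:div} b) and Lemma~\ref{l:prod} b), and the latter by Lemma~\ref{l:forms} a). Both contribute at most a constant times
\[
N^{1-\alpha}XY_N\le\eps^2X\Gamma_NM_N^2 .
\]

The term $a[v,F]$ is bounded by \eqref{vF}. In the last two terms we insert \eqref{F}. For all $R_L$, and for $E_L$ with $L\ge C'N$, we apply Lemma~\ref{l:source} to one copy of $v$ and put the others in $L^\infty$. The boundedly many remaining $E_L$ give $N^{1+\alpha}$ times forms of degree at least five, with $|\zeta|\le\delta$ and $|\xi|\ge c_0$. Lemma~\ref{l:forms} a) applies to them as before.
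\end{proof}

\section{Strichartz and bilinear estimates}\label{s:morawetz}

In this section we bound $X$ and complete the proof of Theorem~\ref{t:env}.

\begin{proposition}\label{p:X}
We have $X_6\lesssim1+\eps X$ and $X\lesssim1+(XX_6)^{\frac12}+\eps X$. Consequently $X\lesssim1$ if $\eps$ is small.
\end{proposition}

By Proposition~\ref{p:R} and \eqref{Lstar}, the bound \eqref{RL} holds with $O(1+\eps X)$ in place of $X$. We treat \eqref{D}, \eqref{S} and \eqref{T} in turn.

Let $\rho$ be a density at scale $N$, and let $\tilde\rho$ be any translate of a density at scale $K\le N$. By \eqref{df},
\[
\frac d{dt}\iint_{x>x'}\rho(x)\tilde\rho(x')=\int(\rho\tilde j-j\tilde\rho)\,dx+\iint_{x>x'}R(x)\tilde\rho(x')+\rho(x)\tilde R(x') .
\]
Proposition~\ref{p:R} then yields the interaction estimate
\begin{equation}\label{int}
\Big|\iint(j\tilde\rho-\rho\tilde j)\,dx\,dt\Big|\lesssim(1+\eps X)\Gamma_KM_N^2M_K^2 .
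\end{equation}

For each band $I$ we use a multiplier $p=\chi^3$, with $0\le\chi\in C_c^\infty(I)$. We fix finitely many bands such that the interiors of the sets $\{\chi=1\}$ cover $[\frac12,2]$. For band symbols we always take $\kappa=\psi(2\zeta/\delta)$, which leaves the quadratic terms unchanged.

\subsection{Comparable frequencies}

Let $2\le K\le N<C_0K$. In this subsection and the next we rescale to $N=1$. Then $M:=M_N\le\eps$ and $Y:=Y_N=\Gamma_NM^4$.

Let $z=p(D)v^N$. Let $\rho^0$ and $\rho^1$ be the densities of the band symbols
\[
B^0(\xi,\eta)=\tfrac12p(\xi)p(\eta),\qquad B^1(\xi,\eta)=\tfrac12(\xi+\eta)B^0(\xi,\eta).
\]
Their quadratic parts are $|z|^2$ and $\operatorname{Re}(\bar zDz)$. For a second band at scale $K$ and a translation by $y$, define $\tilde z$, $\tilde\rho^0$, $\tilde\rho^1$ in the same way, with quadratic parts $|\tilde z|^2$ and $\operatorname{Re}(\bar{\tilde z}D\tilde z)$. By \eqref{int},
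\begin{equation}\label{J}
\Big|\iint\JJ\Big|\lesssim(1+\eps X)Y,\qquad\JJ=j^1\tilde\rho^0-\rho^1\tilde j^0-j^0\tilde\rho^1+\rho^0\tilde j^1 .
\end{equation}
We write $\JJ_n$ for the part of $\JJ$ of degree $n$.

Let $\xi,-\eta,\xi',-\eta'$ be the frequencies of $z,\bar z,\tilde z,\bar{\tilde z}$. In $\int\JJ_4\,dx$ they sum to zero, and we put
\[
h=\xi-\eta=\eta'-\xi',\qquad\lambda=\xi-\eta'=\eta-\xi' .
\]
As a form in $z,\bar z,\tilde z,\bar{\tilde z}$, this integral has the symbol
\[
\lambda\big(\gamma(\xi,-\eta)-\gamma(\xi',-\eta')\big)=\lambda^2W,\qquad W=\int_0^1\!\!\int_0^1\omega''(\xi'+\tau h+\tau'\lambda)\,d\tau\,d\tau'>0 .
\]
Moreover $\Omega=h\lambda W$. Define the smooth positive symbol
\[
w(\xi,\eta')=\Big(\frac{\omega'(\xi)-\omega'(\eta')}{\xi-\eta'}\Big)^{\frac12}.
\]
The difference $W-w(\xi,\eta')w(\eta,\xi')$ vanishes at $h=0$, so it equals $hW_1$ with $W_1$ smooth. Therefore
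\[
\lambda^2W=\lambda^2w(\xi,\eta')w(\eta,\xi')+\Omega\cdot\lambda W_1/W .
\]

The first term gives $\|\D_xw[z,\bar{\tilde z}]\|_{L^2_x}^2$. To remove the second, we differentiate
\[
Q(t)=\int(\lambda W_1/W)[z,\bar z,\tilde z,\bar{\tilde z}]\,dx=O(M^4)
\]
in time. The terms containing $F^N$ or $F^K$ contribute $O(\eps XY)$, by \eqref{vF} and the $L^\infty$ bound for the other two factors. The quadratic nonlinearity gives a sum $\mathcal Q_5$ of forms of degree five. We obtain
\begin{equation}\label{J4}
\iint\JJ_4=\|\D_xw[z,\bar{\tilde z}]\|_{L^2}^2+\iint\mathcal Q_5+O((1+\eps X)Y).
\end{equation}

Only $\zeta=0$ contributes to these integrals, so Lemma~\ref{l:forms} a) applies to $\mathcal Q_5$ and to $\JJ_n$ for $n\ge5$. Uniformly in $y$, this gives
\[
\|\D_xw[z,\bar{\tilde z}]\|_{L^2}^2\lesssim\big(1+(XX_6)^{\frac12}+\eps X\big)Y .
\]
Since $1/w$ is smooth, we may remove $w$ by superposing translations. Summing over the bands gives \eqref{D} with the constant claimed in Proposition~\ref{p:X}.

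\subsection{The Strichartz estimate}

Now take $K=N$, the same band twice, and $y=0$. Then $\JJ=2(\rho^0j^1-\rho^1j^0)$. We call a form \emph{negligible} if its space-time integral is $O(\eps XY)$. By Lemma~\ref{l:prod} b) and c), with the remaining factors in $L^\infty$, the following forms are negligible:
\begin{itemize}
\item those of degree five with two disjoint good pairs;
\item those of degree six with a good pair and one further high frequency;
\item those of degree at least seven with two high frequencies.
\end{itemize}

The term $\mathcal Q_5$ is negligible. Indeed, whichever factor is replaced by the nonlinearity, one of the two expressions for $\lambda$ involves only untouched factors. This is one good pair. The other three frequencies have sum at most $\delta$ in size, and one of them lies in $\pm I$. After a partition of unity they contain a separated pair.

Let $\xi,-\eta$ be the frequencies of the quadratic density or flux. For $n=3,4$, the terms of $\frac12\JJ_{n+2}$ with such a quadratic part have the symbol
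\begin{equation}\label{Jn}
p(\xi)p(\eta)\Big[\big(j_n^1-\gamma(\xi,-\eta)\sigma_n^1\big)-\tfrac12(\xi+\eta)\big(j_n^0-\gamma(\xi,-\eta)\sigma_n^0\big)\Big].
\end{equation}

\emph{Degree five.} Here $n=3$, and we use the regions in the proof of Lemma~\ref{l:div}. Region (I) does not contribute. We may assume $\xi_1>0$, the other sign being symmetric.

In region (II), the pair $(\xi_2,\xi_3)$ is separated. The difference $\gamma(\xi,-\eta)-\omega'(\xi_1)$ is a combination of $\xi-\eta$ and $\xi_1-\eta$ with smooth coefficients, so it is negligible. Once $\gamma(\xi,-\eta)$ is replaced by $\omega'(\xi_1)$, the bracket vanishes by \eqref{II}.

In region (III), we replace $(\xi,\eta)$ by $(\xi_1,-\xi_2)$ inside the bracket. The error is a combination of $\xi-\eta$, $\xi_1-\eta$ and $\xi+\xi_2$. Each of these leaves $\xi_1$ or $\xi_2$ free to form a separated pair with $\xi_3$, so the error is negligible. By \eqref{III}, and since $a(0,\cdot)=0$ for band symbols, the bracket becomes
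\[
\tfrac23\big(B^1(\xi_1,-\xi_2)-\tfrac12(\xi_1-\xi_2)B^0(\xi_1,-\xi_2)\big)=0 .
\]

\emph{Degree six.} The products of two cubic terms contain a separated pair and are negligible. So is the part of \eqref{Jn} coming from the rays through $(1,1,1,-3)$, and the nonsmooth part of $j_4$. There remain six equal contributions, one for each arrangement of signs in the quartic symbol. Each has a smooth symbol, with three positive and three negative high frequencies.

A smooth symbol of this kind which vanishes on the diagonal $(r,-r,r,-r,r,-r)$ is a combination of sums of two frequencies of opposite signs. It is thus negligible, and only the diagonal values matter. We have $B_0^0=p^2/2$ and $B^1_0=rB_0^0$. By Lemma~\ref{l:diag}, the diagonal value of \eqref{Jn} is
\[
p^2\big[\beta_0rB_0^0+\beta_1(rB_0^0)'-r\beta_0B_0^0-r\beta_1(B_0^0)'\big]=\tfrac12\beta_1p^4 .
\]
The function $\varphi=(6\beta_1)^{\frac16}\chi^2$ is smooth and satisfies $\varphi^6=6\beta_1p^4$. Hence
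\[
\iint\JJ_6=\|\varphi(D)v^N\|_{L^6}^6+O(\eps XY).
\]

All terms of higher degree are negligible. From \eqref{J} and \eqref{J4} we conclude that
\[
\|\D_xw[z,\bar z]\|_{L^2}^2+\|\varphi(D)v^N\|_{L^6}^6\lesssim(1+\eps X)Y .
\]
Summing over the bands gives $X_6\lesssim1+\eps X$.

\subsection{Unbalanced frequencies}\label{s:unbal}

We return to the original units. Let $K\le N/C_0$ and $z=p(D/N)v^N$. At scale $N$ we use the band symbol
\[
B(\xi,\eta)=\tfrac12p(\xi)p(\eta)/\gamma(\xi,-\eta),
\]
whose quadratic flux is $N^\alpha|z|^2$. At scale $K$ we use $a=\psi(\xi_1/2)\psi(\xi_2/2)$, together with a smooth $\kappa$ such that $\kappa(0)=1$ and $\check\kappa\ge0$. The quadratic density at scale $K$ is then $\kappa(D/K)b_K^2$.

We have $b_K^2\prec\kappa(D/K)b_K^2$. Indeed, $b_K$ is reproduced by a Schwartz kernel at scale $K^{-1}$, and the modulus of that kernel is bounded by a superposition of translates of the kernel of $\kappa(D/K)$.

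Put $U=\sup_y\|zT_yb_K\|_{L^2}^2$. In \eqref{int}, the supremum over translations of the quartic part of $\iint j\tilde\rho$ is at least $cN^\alpha U$. The quartic part of $\iint\rho\tilde j$ is at most $CK^\alpha U$ in size. Here $c$ and $C$ depend only on $\alpha$ and $\delta$. We fix $C_0$ so that $CK^\alpha\le\frac c2N^\alpha$ whenever $K\le N/C_0$.

Consider the terms of higher degree. The parts of degree $n$ of $\rho$ and $N^{-\alpha}j$ are $\prec\eps^{n-2}H_N^2$. Those of $\tilde\rho$ and $K^{-\alpha}\tilde j$ are $\prec\eps^{n-2}|g|^2$, for a fixed factor $g$ at scale $K$ and its translates. If $N/K$ is large enough for Lemma~\ref{l:prod} d), these terms contribute $O(\eps X\Gamma_KM_N^2M_K^2)$. Otherwise $K\approx N$, and they are $N^{3\alpha}$ times forms of degree at least five, so Lemma~\ref{l:forms} a) applies. In both cases,
\[
N^\alpha U\lesssim\big(1+(XX_6)^{\frac12}+\eps X\big)\Gamma_KM_N^2M_K^2 .
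\]
Summing over the bands gives \eqref{T} with the claimed constant. This proves Proposition~\ref{p:X}.

\subsection{Closing the bootstrap}

We now know that $X\lesssim1$. Recall also that $\Gamma_K\le2$ for $K\ge K_0$.

\emph{Part a).} Take the density at scale $K\ge K_0$ with $a=\psi(\xi_1)\psi(\xi_2)$ and $\kappa(0)=1$. By Lemma~\ref{l:point} and \eqref{E2},
\[
\int\rho\,dx=\|P_{\le K}v^K\|_{L^2}^2+O(\eps M_K^2)=\|P_{\le K}u\|_{L^2}^2+O(\eps M_K^2).
\]
Integrating \eqref{df} and using Proposition~\ref{p:R} gives a). For small $\eps$ it follows that $\|P_{\le K}u\|_{L^\infty L^2}\le\frac34M_K$ when $K\ge K_0$. The same holds for $K<K_0$, because $\|P_{\le K}u(t)\|_{L^2}$ is nondecreasing in $K$ and $M_K=M_{K_0}$. This improves \eqref{boot}.

\emph{Part b).} Let $\vartheta$ be a Schwartz function with frequencies in $[-\frac14,\frac14]$ and $|\vartheta|\ge1$ on $[0,1]$. Let $X_{loc}<\infty$ be the best constant in
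\[
\sup_y\|z_NT_y\vartheta\|_{L^2}^2\le X_{loc}\Gamma_NN^{-\alpha}M_N^2 .
\]
We use the density at scale $N$ from Section~\ref{s:unbal}, and repeat the proof of \eqref{int} with $\tilde\rho=T_y|\vartheta|^2$ and $\tilde j=\tilde R=0$. This gives $|\iint j\,T_y|\vartheta|^2|\lesssim\Gamma_NM_N^2$. Since $j-N^\alpha|z|^2\prec\eps N^\alpha H_N^2$, and the case $N=1$ is trivial, we find $X_{loc}\lesssim1+\eps X_{loc}$. Hence $X_{loc}\lesssim1$.

Let $N\ge K_0$. By Lemma~\ref{l:point}, the difference $P_Nu-z_N=P_N\sum_{L\ge\Lambda N}\varrho_L$ is $O(N\mu_N)$ in $L^\infty$. By the bound just proved, it is $O(N^{-\alpha}\mu_N)$ in $L^1(T_y|\vartheta|^2dx\,dt)$. Thus
\[
\|P_Nu\,T_y\vartheta\|_{L^2}^2\lesssim N^{-\alpha}M_N^2+N^{1-\alpha}\mu_N^2 .
\]
The functions $P_Nu\,T_y\vartheta$ are almost orthogonal, and $\alpha>1$. Summing over $N>K$ gives b).

\emph{Part c).} By Lemma~\ref{l:point}, $P_{\le K}(u-v^N)$ is $O(K^{\frac12}\mu_N)$ in $L^\infty L^2$. By the same lemma and \eqref{small}, $P_{\le K}(\D_tv^N-F^N)$ is bounded in $L^\infty L^2$ by a constant $C_N$. For $L\ge\Lambda N$, Lemma~\ref{l:forms} b) and the Cauchy-Schwarz inequality give
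\[
\|P_{\le K}E_L\|_{L^1}\lesssim T^{\frac12}(L^{-\alpha}M_L^2)^{\frac32}.
\]
With \eqref{F}, \eqref{RL} and Bernstein's inequality we obtain $\|P_{\le K}F^N\|_{L^1L^2}\le C_{K,T}\,\mu_N$. This proves c), and completes the proof of Theorem~\ref{t:env}.

\section{Global well-posedness}

In this section we deduce Theorem~\ref{t:apriori} and parts a) and b) of Theorem~\ref{t:main}. We fix $-\frac\alpha2\le s<0$. Negative times are handled by the symmetry $u(t,x)\mapsto u(-t,-x)$.

\subsection{The a priori bound}

Let $N_0\le K_0$ be dyadic. Apply Theorem~\ref{t:env} to the rescaled solution $N_0^{-\alpha}u(N_0^{-1-\alpha}t,N_0^{-1}x)$, with the envelope $N_0^{\frac12-\alpha}M_{N_0K}$. We see that the theorem remains true if \eqref{E2} is assumed only for $K\ge N_0$, and the condition on $T$ is replaced by
\begin{equation}\label{time}
N_0^{1+\alpha}T\le(K_0/N_0)^A .
\end{equation}
Only the constants in part c) then depend on $N_0$.

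Let $\theta=\frac14\min(|s|,\alpha-1)$. For $f\in H^s$ put
\[
c_K(f)=K^{-\theta}\|f\|_{H^s}+\sup_L\ \min(K/L,L/K)^\theta L^s\|P_{\le L}f\|_{L^2}.
\]
This is subadditive in $f$. Since $s<0$, we have $\|c(f)\|_{\ell^2}\approx\|f\|_{H^s}$. Set $M_K(f)=2K^{-s}c_K(f)$ for $K\ge K_0$, and $M_K(f)=M_{K_0}(f)$ for $K<K_0$. For $f\ne0$, condition \eqref{E1} holds, and $\|P_{\le K}f\|_{L^2}\le\frac12M_K(f)$.

Since $\alpha+2s\ge0$, for $K\ge K_0$ we have $\mu_K\lesssim K^{-\alpha-2s}\sum_{L\ge K}c_L^2$. Also $M_K\ge K^{-s-\theta}\|f\|_{H^s}$. Treating $K\ge K_0$ and $N_0\le K<K_0$ separately, we find
\[
\frac{K^{\frac12}\mu_K}{M_K}\lesssim\Big(K_0^{\theta-\frac{\alpha-1}2}+N_0^{\frac12-\alpha}K_0^{\frac\alpha2}\Big)\|f\|_{H^s},\qquad K\ge N_0 .
\]
Fix an integer $\ell$ with $(1+\frac1\ell)\frac\alpha2<\alpha-\frac12$, and take
\[
N_0=2^{n\ell},\qquad K_0=2^{n(\ell+1)},\qquad A=\ell(1+\alpha)+(\ell+1)/\nu .
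\]
For $\|f\|_{H^s}\le r_0$, condition \eqref{E2} holds once $n$ is large in terms of $r_0$ and $\eps$. Condition \eqref{time} holds once $K_0\ge T^\nu$. For $\eps=\eps_0$ and $T\ge1$ we may thus take $K_0\le C(r_0)T^\nu$.

The smooth solution with datum $f$ then satisfies, for $|t|\le T$ and $K\ge K_0$,
\begin{equation}\label{tail}
\|u(t)\|_{H^s}\lesssim K_0^{|s|}\|f\|_{H^s},\qquad\|P_{>K}u(t)\|_{H^s}^2+\mu_K\lesssim\sum_{L\ge K}c_L(f)^2 .
\end{equation}
As $|s|\le1$, this proves Theorem~\ref{t:apriori} for smooth solutions. The bound passes to the limits constructed below.

\subsection{Proof of Theorem~\ref{t:main} a)}

We use \cite[Theorem 1.1]{AL} in the following form, obtained there by scaling to small data. For $s>\frac34(1-\alpha)$ and $r>0$ there is $\tau(r)>0$ such that, if smooth data of norm at most $r$ converge in $H^s$, then the solutions converge in $C([-\tau,\tau];H^s)$.

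Let smooth data converge in $H^s$, and fix $T$. By Theorem~\ref{t:apriori}, the solutions are bounded in $H^s$ on $[-T,T]$ by some $r$. Finitely many applications of the local result, with step $\tau(r)$, give convergence on $[-T,T]$.

\subsection{Existence}\label{s:exist}

Let $f_n\in H^\infty$ converge to $f$ in $H^s$, and let $u_n$ be the corresponding solutions. Fix $T$. Since $c_K(f_n)\le c_K(f)+c_K(f_n-f)$, the last sum in \eqref{tail} tends to zero as $K\to\infty$, uniformly in $n$. By Theorem~\ref{t:env} c), for each $K$ the functions $P_{\le K}u_n$ are bounded and equicontinuous with values in $L^2$.

By the Arzel\`a-Ascoli theorem, along a subsequence each $P_{\le K}u_n(t)$ converges weakly in $L^2$, uniformly for $|t|\le T$. The limits are $P_{\le K}\tilde u(t)$ for a function $\tilde u$ which inherits the tail bound and the equicontinuity. Hence $\tilde u\in C([-T,T];H^s)$ and $\tilde u(0)=f$.

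The functions $P_{\le K}u_n$ are band limited, so they also converge locally uniformly. Theorem~\ref{t:env} b) then shows that $u_n\to\tilde u$ in $L^2_{loc}$. So $\tilde u$ solves \eqref{eq} in the sense of distributions. A diagonal argument in $T$ gives a global solution.

\subsection{Generic well-posedness}

We first show that \eqref{eq} is globally well-posed in $H^s$ at every $f\in H^\infty$. For $f=0$ this follows from \eqref{tail}, so let $f\ne0$. Let $u$ be the smooth solution with datum $f$, and let $f_n,u_n,\tilde u$ be as in Section~\ref{s:exist}.

We use the envelopes $2\|f\|_{L^2}+M_K(f_n-f)$. Given $\eps$, both summands satisfy \eqref{E2} with $\eps/2$ if $N_0$ and $K_0$ are chosen as above and large enough, uniformly in $n$. The sum then satisfies \eqref{E2} with $\eps$. For fixed $K$ we have $M_K(f_n-f)\to0$, so Theorem~\ref{t:env} a) gives
\[
\limsup_n\sup_{|t|\le T}\|P_{\le K}u_n(t)\|_{L^2}^2\le(1+C\eps)\|f\|_{L^2}^2
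\]
for $K\ge K_0$. By monotonicity this holds for all $K$. Letting $\eps\to0$, we obtain
\begin{equation}\label{sharp}
\limsup_n\sup_{|t|\le T}\|P_{\le K}u_n(t)\|_{L^2}\le\|f\|_{L^2}\qquad\text{for all }K .
\end{equation}
In particular $\|\tilde u(t)\|_{L^2}\le\|f\|_{L^2}=\|u(t)\|_{L^2}$.

Since $\tilde u\in L^\infty L^2$, we may test its equation with $u$. This gives
\[
\frac d{dt}\int\tilde uu\,dx=-\int(\tilde u-u)^2u_x\,dx,
\]
and therefore
\[
\|\tilde u(t)-u(t)\|_{L^2}^2\le2\|f\|_{L^2}^2-2\int\tilde uu\,dx=2\int_0^t\!\!\int(\tilde u-u)^2u_x\,dx\,dt' .
\]
Gronwall's inequality shows that $\tilde u=u$. So the whole sequence converges to $u$ in the weak sense of Section~\ref{s:exist}.

If $t_n\to t$ in $[-T,T]$, then weak convergence and \eqref{sharp} give
\[
\limsup_n\|P_{\le K}(u_n(t_n)-u(t))\|_{L^2}^2\le\|f\|_{L^2}^2-\|P_{\le K}u(t)\|_{L^2}^2 .
\]
The left side is nondecreasing in $K$, and the right side tends to zero as $K\to\infty$. Hence the left side vanishes for every $K$. Together with the uniform tail bound, this proves that $u_n\to u$ in $C([-T,T];H^s)$.

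Finally, let $U_k$ be the set of points of $H^s$ having a neighborhood in which the solutions with smooth data form a set of diameter less than $1/k$ in $C([-k,k];H^s)$. Each $U_k$ is open, and $\bigcap_kU_k$ is exactly the set of points at which the equation is globally well-posed. This $G_\delta$ set contains $H^\infty$, so it is dense. The proof of Theorem~\ref{t:main} b) is complete.

\section{Ill-posedness}

It remains to prove Theorem~\ref{t:main} c). The mechanism is the release of the mean flow of a wave packet, as in the KdV results \cite{Mol,Carles}. The conservation laws let us detect it without constructing an approximate solution.

Let $s<-\frac\alpha2$. By density and a diagonal argument, it suffices to consider a datum $f\in H^\infty$. Choose $\beta$ with $\frac\alpha2<\beta<\min(-s,\alpha-\frac12)$. Choose real functions $g,\varphi\in C_c^\infty$ with $g\ne0$ and $\varphi'=1$ on the support of $g$. Let $u$ solve \eqref{eq} with
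\[
u(0)=f+N^\beta g(x)\cos(Nx).
\]
Then $\|u(0)-f\|_{H^s}\lesssim N^{\beta+s}\to0$ as $N\to\infty$.

We use the conservation laws and the inequality
\[
\|u\|_{L^3}^3\lesssim\|u\|_{L^2}^{3-\frac1\alpha}\|u\|_{H^{\alpha/2}}^{\frac1\alpha},
\]
where all norms are now in $x$. Since $\beta<\alpha-\frac12$, we obtain for all $t$
\[
\|u(t)\|_{L^2}\lesssim N^\beta,\qquad\|u(t)\|_{H^{\alpha/2}}^2+\|u(t)\|_{L^3}^3\lesssim N^{2\beta+\alpha}.
\]

The commutator $[\varphi',i\omega(D)]$ maps $H^{\alpha/2}$ to $H^{-\alpha/2}$, because
\[
|\omega(\xi)-\omega(\eta)|\lesssim\langle\xi-\eta\rangle^{1+\alpha}\langle\xi\rangle^{\frac\alpha2}\langle\eta\rangle^{\frac\alpha2}.
\]
It follows that
\[
\frac d{dt}\int u^2\varphi'\,dx=\langle[\varphi',i\omega(D)]u,u\rangle-\frac43\int u^3\varphi''\,dx=O(N^{2\beta+\alpha}).
\]
At time zero we have $\int u^2\varphi'\,dx\gtrsim N^{2\beta}$ for large $N$. This lower bound therefore persists on $[0,t_N]$, where $t_N=cN^{-\alpha}$ and $c$ is small. On that interval,
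\[
-\frac d{dt}\int u\varphi\,dx=\int u^2\varphi'\,dx+\int u\,|D|^\alpha\varphi'\,dx\gtrsim N^{2\beta}.
\]
Since $\int u(0)\varphi\,dx=O(1)$, we conclude that $|\int u(t_N)\varphi\,dx|\gtrsim N^{2\beta-\alpha}\to\infty$. Hence $\|u(t_N)\|_{H^s}\to\infty$, which completes the proof.

\begin{thebibliography}{99}

\bibitem{AL} A.~Ai and G.~Liu. The dispersion generalized Benjamin-Ono equation. arXiv:2407.01472, 2024.

\bibitem{BK} T.~Buckmaster and H.~Koch. The Korteweg-de Vries equation at $H^{-1}$ regularity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32, 2015.

\bibitem{Carles} R.~Carles. Norm inflation and loss of regularity in negative Sobolev spaces for KdV and KP. arXiv:2605.23698, 2026.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$. \emph{J. Amer. Math. Soc.}, 16, 2003.

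\bibitem{DS} E.~Dumas and F.~Sueur. Cauchy problem and quasi-stationary limit for the Maxwell-Landau-Lifschitz and Maxwell-Bloch equations. arXiv:1006.3642, 2010.

\bibitem{Galeati} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100, 2026.

\bibitem{Herr} S.~Herr. Well-posedness for equations of Benjamin-Ono type. \emph{Illinois J. Math.}, 51:951--976, 2007.

\bibitem{HIKK} S.~Herr, A.~D. Ionescu, C.~E. Kenig, and H.~Koch. A para-differential renormalization technique for nonlinear dispersive equations. \emph{Comm. Partial Differential Equations}, 35:1827--1875, 2010.

\bibitem{IMT} M.~Ifrim, R.~Martinez, and D.~Tataru. Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS. arXiv:2608.17156, 2026.

\bibitem{IT1} M.~Ifrim and D.~Tataru. Global solutions for 1D cubic defocusing dispersive equations: Part I. \emph{Forum Math. Pi}, 11, 2023.

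\bibitem{IT4} M.~Ifrim and D.~Tataru. Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations. Preprint, 2024.

\bibitem{Johnson} M.~A. Johnson. Stability of small periodic waves in fractional KdV-type equations. \emph{SIAM J. Math. Anal.}, 45, 2013.

\bibitem{KLV} R.~Killip, T.~Laurens, and M.~Visan. Sharp well-posedness for the Benjamin-Ono equation. \emph{Invent. Math.}, 236, 2024.

\bibitem{KV} R.~Killip and M.~Visan. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math.}, 190, 2019.

\bibitem{Liu} B.~Liu. A priori bounds for KdV equation below $H^{-3/4}$. \emph{J. Funct. Anal.}, 268, 2015.

\bibitem{Mol} L.~Molinet. A note on ill posedness for the KdV equation. \emph{Differential Integral Equations}, 24, 2011.

\bibitem{MST} L.~Molinet, J.-C. Saut, and N.~Tzvetkov. Ill-posedness issues for the Benjamin-Ono and related equations. \emph{SIAM J. Math. Anal.}, 33:982--988, 2001.

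\bibitem{MZ} L.~Molinet and W.~Zhu. $L^2(\R)$-unconditional well-posedness for low dispersion fractional KdV equations. arXiv:2604.20405, 2026.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42, 2009.

\bibitem{Tao} T.~Tao. Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$. \emph{J. Hyperbolic Differ. Equ.}, 1:27--49, 2004.

\end{thebibliography}

\end{document}
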